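\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{lmm}[thrm]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\qi{\mathbf i}
\def\qj{\mathbf j}
\def\qk{\mathbf k}
\def\om{\omega}
\def\eps{\varepsilon}
\def\tcut{t_{\operatorname{cut}}}
\def\la{\langle}
\def\ra{\rangle}
\def\RE{\operatorname{Re}}
\def\IM{\operatorname{Im}}
\def\spann{\operatorname{span}}

\begin{document}
\title{Cut time in sub-Riemannian problems of Engel, Cartan and rolling type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A family of sub-Riemannian problems indexed by a real polynomial is considered. Polynomials of degree four give the Engel and Cartan groups, Carnot groups with growth vectors $(3,6,7)$ and $(3,6,9)$, and the rolling of two spaces of different constant curvatures in dimensions two and three (on a double cover of the configuration space).

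For all these problems the cut time of every geodesic is found. It is determined by the loss of positivity of an explicit quadratic form on a Paley--Wiener space. Except for lines, circles and helices, it is the first Maxwell time of a reflection. In any degree the form bounds the cut time from below, and in degree five this bound can be strict.
\end{abstract}
\maketitle

\section*{Introduction}
The cut time of an arclength parameterized sub-Riemannian geodesic $\gamma$ is
$$\tcut(\gamma)=\sup\{T>0\mid \gamma|_{[0,T]}\text{ is a length minimizer}\}.$$
A Maxwell point is a point where $\gamma$ meets another geodesic with the same origin and length. Symmetries produce such points, and hence upper bounds on $\tcut$. The difficulty lies in the lower bound.

Ardentov and Sachkov~\cite{AS15} proved that on the Engel group the cut time is the first Maxwell time of the reflections. They used a parameterization of geodesics by elliptic functions~\cite{AS11}, estimates of conjugate time~\cite{AS13}, and properness of the exponential mapping. Ardentov and Hakavuori~\cite{AH} carried out this program on the Cartan group, using~\cite{S21}.

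The Cartan group is the nilpotent approximation of the problem of a ball rolling on a plane without slipping or twisting. Geodesics of the rolling problem were described in~\cite{J}, and for other space forms in~\cite{JZ}. Its Maxwell points and the resulting upper bounds were studied in~\cite{S10,MS,MP}, where global optimality is left open; see also the survey~\cite{S23}.

The aim of this paper is to extend the theorems of~\cite{AS15,AH} to a family that contains all these problems, the rolling ball being taken on the universal cover $\R^2\times SU(2)$. Each problem is given by a polynomial $m$. The argument has four steps:
\begin{enumerate}
\item A horizontal curve is encoded by an entire function whose exponential type is at most the length. The endpoint is the remainder of this function modulo $m$.
\item A covector $P$ defines a quadratic form $Q$, positive up to a time $t_Q(P)$. A contour integral gives $\tcut\ge t_Q(P)$ for every $m$ (Th.~\ref{th:lower}).
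\item If $\deg m=4$, the kernel of $Q$ produces a Maxwell point (Th.~\ref{th:maxwell}).
\item Lines and helices are treated separately. The result is $\tcut=\sup_P t_Q(P)$ for every geodesic when $\deg m=4$ (Th.~\ref{th:main}).
\end{enumerate}
We also show that the last equality does not extend to degree five (Th.~\ref{th:five}). The proofs use neither elliptic functions nor conjugate points, and are independent of~\cite{AS15,AH}.

Several ingredients are known. The geodesic equations in degree four are those of elasticae and Kirchhoff rods~\cite{J,JZ,LS}, written in Lax form. The reflections extend those of~\cite{AS11,S10}. Growth of a development was used to measure length by Hambly and Lyons~\cite{HL}. Pell-type identities for entire functions are classical in Chebyshev approximation~\cite{Akh}. For lines we use Dines' convexity argument~\cite{D} and the second order open mapping argument of~\cite[Ch.~20]{notes}.

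\section{Problem statement and geodesics}
\subsection{Problem statement}
Let $\HH$ be the quaternions, with units $\qi,\qj,\qk$, conjugation $a^*$, scalar product $\la a,b\ra$, and imaginary subspace $\HH_0$. These operations are extended $\C$-linearly to $\HH\otimes\C\cong\operatorname{Mat}_2(\C)$, which carries the operator norm. The symbols $i$, $\RE$, $\IM$ and the bar refer to the factor $\C$. An entire function is called real if it takes values in $\R$ or $\HH$ on the real axis.

Fix a rank $r\in\{2,3\}$ and put
$$U=\spann(\qi,\qj),\ \ K=\exp(\R\qk)\quad(r=2);\qquad U=\HH_0,\ \ K=\exp(\HH_0)\quad(r=3).$$
Let $\mathfrak k$ be the Lie algebra of $K$. Let $m(\om)$ be a real monic polynomial of degree $d\ge3$, even or odd if $r=2$. Let $\mathcal G$ be the identity component of the group of $g\in\HH[\om]/(m)$ with $g^*g=1$; for $r=2$ we also require $g(-\om)=\qk g(\om)\qk^{-1}$. Denote its Lie algebra by $\mathfrak g$. There are two types of problem.
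\begin{itemize}
\item[I.] Put $m_0=m$ and $E=\{0\}$.
\item[II.] Assume that $\om^2\mid m$, and that $d$ is even if $r=2$. Fix a unit vector $v\in U$, and put $m_0=m/\om$, $E=U\cap v^\perp$.
\end{itemize}
The state space is $M=(1+m_0E)\backslash\mathcal G/K$. The horizontal vectors are the images of $g\om u$, $u\in U$, with norm $|u|$. If $m(0)=0$, this is a left-invariant structure on the Lie group $\{g\in\mathcal G\mid g(0)=1\}/(1+m_0E)$. In all cases the structure is homogeneous and bracket generating, so minimizers exist.

The \emph{development} of a control $u(t)\in U$ is the solution of
$$\dot\Phi=\om\Phi u,\qquad \Phi(0,\om)=1,\qquad \om\in\C.$$
It is a real entire function of $\om$ with $\Phi^*\Phi=1$ and $\Phi(t,0)=1$. If $l=\int|u|\,dt$ is the length, then
\begin{equation}\label{growth}
\|\Phi^{\pm1}\|\le e^{l|\IM\om|}.
\end{equation}
The horizontal curve with control $u$ is the projection of $\Phi(t)\bmod m$. Thus two curves with final developments $\Phi$, $\Phi_1$ have the same endpoint iff
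\begin{equation}\label{same}
\Phi_1g-\Phi\equiv m_0v'\pmod m\qquad\text{for some }g\in K,\ v'\in E.
\end{equation}

\subsection{Problems of degree four}
The family includes the following problems.
\begin{center}
\begin{tabular}{|c|c|c|l|}
\hline
$r$ & $m$ & type & problem\\ \hline
2 & $\om^4$ & II & Engel group\\
2 & $\om^4$ & I & Cartan group\\
3 & $\om^4$ & II, I & Carnot groups $(3,6,7)$, $(3,6,9)$\\
2 & $\om^2(\om^2\mp1)$ & II & $\R\times SU(2)$, $\R\times SL_2(\R)$\\
2, 3 & $(\om^2-\frac{\kappa_1}4)(\om^2-\frac{\kappa_2}4)$ & I & rolling, curvatures $\kappa_1\ne\kappa_2$\\ \hline
\end{tabular}
\end{center}
In the first row take $v=\qj$, $X_1=\om\qi$, $X_2=\om\qj$. Then $[X_1,X_2]=2\om^2\qk$ and $[X_1,[X_1,X_2]]=-4\om^3\qj$, while $[X_2,[X_1,X_2]]\in m_0E$. This is the Engel algebra with the metric of~\cite{AS15}.

For the last row, the group $\mathcal G$ of the polynomial $\om^2-\kappa/4$ is the spin double cover of the motion group of the $r$-dimensional space form of curvature $\kappa$. By the Chinese remainder theorem, $M$ consists of pairs of spin frames modulo simultaneous rotation, both frames being driven by the same control. So $M$ is a double cover of the configuration space of rolling, and $l$ is the length of the contact curve. For the unit ball on a plane, $M=\R^2\times SU(2)$.

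\subsection{Geodesics}
The pairing $(P,\xi)_m=\sum\operatorname{Res}\la P,\xi\ra/m$ is invariant and nondegenerate on $\HH_0[\om]/(m)$. It identifies covectors of $M$ with polynomials $P=\sum_{j\le d-2}P_j\om^j$, $P_j\in\HH_0$, such that $P_0\perp E$. For $r=2$ the coefficients $P_{d-2},P_{d-3},\dots$ lie alternately in $U$ and $\R\qk$. We have $(P,\om u)_m=\la P_{d-2},u\ra$.

By the Pontryagin maximum principle~\cite{notes}, a minimizer with $|u|=1$ has a nonzero \emph{lift}
\begin{equation}\label{lax}
\dot P=\om[P,u],\qquad\text{that is,}\qquad P(t)=\Phi(t)^{-1}P(0)\Phi(t),
\end{equation}
which is \emph{normal} ($P_{d-2}=u$) or \emph{abnormal} ($P_{d-2}=0$). A \emph{geodesic} is a curve with a normal lift. Its control is analytic on $\R$. The monic polynomial $\Delta=\la P,P\ra=-P^2$ of a normal lift does not depend on $t$.

For $d=4$ a normal lift is $P=u\om^2+P_1\om+P_0$, where
\begin{equation}\label{rod}
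\dot u=[P_1,u],\qquad \dot P_1=[P_0,u],\qquad \dot P_0=0.
\end{equation}
Put $J(t)=\det(P_0,P_1,u)$. A \emph{helix} is a curve with $u(t)=e^{tA}u(0)e^{-tA}$, $A\in\mathfrak k$; this includes circles and lines. It has the normal lift $\om(\om u+A)$.

\begin{lmm}\label{lm:geod}
Let $d=4$. Every minimizer is an arc of a geodesic. If a geodesic is not a helix, then its normal lift is unique and $J\not\equiv0$.
\end{lmm}
\begin{proof}
An abnormal lift $\tilde P_1\om+\tilde P_0$ satisfies $[\tilde P_1,u]=0$ and $\dot{\tilde P}_1=[\tilde P_0,u]$, with $\tilde P_0$ and $|\tilde P_1|$ constant. So $u=\pm\tilde P_1/|\tilde P_1|$, or $\tilde P_1=0$ and $u=\pm\tilde P_0/|\tilde P_0|$. The curve therefore moves forward or backward along a helix. The sign is constant if the curve is minimizing or $u$ is continuous. This proves the first claim. It also proves uniqueness, since the difference of two normal lifts is abnormal.

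Let $J\equiv0$. If $P_0=0$, we have a helix with $A=P_1$. Otherwise $\la P_0,u\ra$ is constant by~\eqref{rod}. The coefficients $2\la P_1,u\ra$ and $|P_1|^2+2\la P_0,u\ra$ of $\Delta$ are constant, hence so is $|\dot u|$. Thus $u$ is constant or rotates uniformly about $P_0$.
\end{proof}

\section{Quadratic form of a geodesic}
In this section $d$ is arbitrary and $P$ is a normal lift of a geodesic.

\subsection{Definition and basic properties}
Choose $c$ greater than the moduli of all roots of $m\Delta$. Let $\sigma=\sqrt\Delta\sim\om^{d-2}$ in the domain $|\om|\ge c$, and let $\Gamma=\R+ic$. Put
\begin{equation}\label{Q}
Q(F)=\RE\int_\Gamma F(\om)^2\,\frac{\sigma(\om)}{m(\om)}\,d\om .
\end{equation}
For a quaternion-valued function, $Q$ is the sum over its four components. Let $W_T$ be the space of real scalar entire functions $F$ of exponential type at most $T$ that are divisible by $m_0$ and satisfy $F/(\om+i)\in L^2(\R)$. Define
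$$t_Q(P)=\sup\{T>0\mid Q(F)>0\text{ for all }F\in W_T\setminus\{0\}\}.$$
For a given type, this number depends only on $m$ and $\Delta$.

Let $n=\deg m_0-1$ and $\hat\varphi(\om)=\int e^{i\om t}\varphi(t)\,dt$. By the Paley--Wiener theorem, $W_T$ consists of the functions $F=m_0\om^{-n}\hat\varphi$ with
$$\varphi\in L^2[-T,T],\qquad \varphi(-t)=\overline{\varphi(t)},\qquad \int t^j\varphi\,dt=0\quad(0\le j<n).$$
Expand $m_0^2\sigma/m=\om^{2n}(1+\sum_{j\ge1}w_j\om^{-j})$. Plancherel's formula gives
\begin{equation}\label{Qtime}
\frac{Q(F)}{2\pi}=\|\varphi\|^2+\RE\iint_{s<t}\chi(t-s)\varphi(s)\overline{\varphi(t)}\,ds\,dt,\qquad
\chi(t)=\sum_{j\ge1}\frac{(-i)^jw_jt^{j-1}}{(j-1)!}.
\end{equation}
For $r=2$ the function $\sigma/m$ is even, so even and odd functions are $Q$-orthogonal.

\begin{lmm}\label{lm:tQ}
We have $t_Q>0$, and:
\begin{enumerate}
\item If $t_Q<\infty$, then $Q\ge0$ on $W_{t_Q}$ and has a nontrivial kernel there.
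\item If $T>t_Q$, then $Q$ takes negative values on $W_T$.
\item $t_Q$ is upper semicontinuous in the coefficients of $m$ and $\Delta$. Replacing these by $\lambda^{-d}m(\lambda\om)$ and $\lambda^{4-2d}\Delta(\lambda\om)$, $\lambda>0$, multiplies $t_Q$ by $\lambda$.
\end{enumerate}
\end{lmm}
\begin{proof}
The form~\eqref{Qtime} is the identity plus a compact operator. After rescaling to $[-1,1]$, this operator is norm continuous in $T$ and tends to zero as $T\to0$. So the infimum of the form on the unit sphere is continuous and nonincreasing in $T$, and is attained when nonpositive. This gives $t_Q>0$ and~(1).

Suppose $Q\ge0$ on $W_T$ with $T>t_Q$. A nonzero null vector $F\in W_{t_Q}$ is then orthogonal to $W_T$. Fix $T'\in(t_Q,T)$. For small $s>0$ and $F'\in W_{T'}$ we get $Q(F\cos s\om,F')=Q(F,F'\cos s\om)=0$. So the kernel on $W_{T'}$ is infinite-dimensional, which is impossible. This proves~(2).

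Semicontinuity follows from~(2), since $\chi$ depends continuously on the coefficients. Scaling follows from the substitution $F(\om)\mapsto F(\lambda\om)$.
\end{proof}

\subsection{The basic identity}
Fix $T>0$ and write $\Phi$, $P$ for $\Phi(T)$, $P(T)$.

\begin{lmm}\label{lm:decay}
For $|\om|\ge c$ we have $\|\Phi(\sigma\mp iP)\|\le C|\om|^{d-2}e^{\mp T\IM\om}$.
\end{lmm}
\begin{proof}
The function $\Psi(t)=\Phi(t)(\sigma-iP(t))=(\sigma-iP(0))\Phi(t)$ satisfies $\dot\Psi=\om\Psi u$. Since $P(t)^2=-\sigma^2$, we have $\Psi P(t)=i\sigma\Psi$. Also $\om(u-P(t)/\sigma)$ is bounded for $|\om|\ge c$, $t\in[0,T]$. Hence $\dot\Psi=\Psi(i\om+O(1))$, and Gronwall's inequality applies to $e^{-i\om t}\Psi$. The other sign is treated in the same way.
\end{proof}

\begin{lmm}\label{lm:identity}
Let $\Phi_1$ be the final development of any control of length at most $T$. Let $g\in K$ and $\Theta=\Phi_1g-\Phi$. Then
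$$Q(\Theta)=-2\pi\sum\operatorname{Res}\frac{\la\Phi P,\Theta\ra}{m}.$$
\end{lmm}
\begin{proof}
By~\eqref{growth} and Lemma~\ref{lm:decay}, the function $\la\Phi(\sigma-iP),\Phi_1g\ra/m$ is $O(|\om|^{-2})$ on and above $\Gamma$. So is $\sigma/m$. Both therefore have zero integral over $\Gamma$. Since $\la\Theta,\Theta\ra=2-2\la\Phi,\Phi_1g\ra$ and $\la\Phi P,\Phi\ra=0$, we obtain
$$\int_\Gamma\la\Theta,\Theta\ra\frac\sigma m\,d\om=-2i\int_\Gamma\frac{\la\Phi P,\Theta\ra}m\,d\om.$$
The last integrand is real meromorphic and is $O(|\om|^{-2})$ in horizontal strips. Its integrals over $\R\pm ic$ are complex conjugate, so the imaginary part of its integral over $\Gamma$ is $-\pi\sum\operatorname{Res}$. Take real parts.
\end{proof}

\subsection{Lower bound of cut time}
\begin{thrm}\label{th:lower}
For any $m$, any geodesic and any normal lift $P$ of it, $\tcut\ge t_Q(P)$.
\end{thrm}
\begin{proof}
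Suppose a curve of length $T_1<T$ has the same endpoint as the geodesic on $[0,T]$. Take $g$ and $v'$ from~\eqref{same}. The components of $\Theta=\Phi_1g-\Phi$ lie in $W_T$. The sum of residues in Lemma~\ref{lm:identity} is $\la P_0,v'\ra=0$, so $Q(\Theta)=0$.

Moreover $\Theta\ne0$. Otherwise
$$\sigma-iP=(\Phi_1g)^{-1}\Phi(\sigma-iP)=O\big(|\om|^{d-2}e^{-(T-T_1)\IM\om}\big)$$
above $\Gamma$, which is false for the scalar part $\sigma$. Thus $Q$ is not positive on $W_T$, and $T\ge t_Q(P)$.
\end{proof}

\section{Maxwell points}
In this section we describe the kernel of $Q$ and show that for $d=4$ it comes from a reflection.

\subsection{The kernel}
Call two real scalar entire functions $(F,G)$ a \emph{pair} if both are $O((1+|\om|)^{d-1}e^{T|\IM\om|})$, the functions $F/(\om+i)$ and $G/(\om+i)^{d-1}$ lie in $L^2(\R)$, and
\begin{equation}\label{pair}
\sigma F-iG=O\big(|\om|^{d-1}e^{-T\IM\om}\big),\qquad \IM\om\ge c+1.
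\end{equation}
The function $F$ determines $G$. Indeed, if $F=0$, then $G$ has polynomial growth and decays along the imaginary axis, so $G=0$. By Lemma~\ref{lm:decay}, each $N\in\HH$ gives a pair
$$F_N=\la N,\Phi\ra,\qquad G_N=\la N,\Phi P\ra.$$

\begin{lmm}\label{lm:kernel}
If $F$ lies in the kernel of $Q$ on $W_T$, then there is a pair $(F,G)$ with $G$ divisible by $m/m_0$.
\end{lmm}
\begin{proof}
Let $\varphi$ correspond to $F$, and put $\psi(t)=\varphi(t)+\int_{s<t}\chi(t-s)\varphi(s)\,ds$. Then $\psi$ is supported in $[-T,\infty)$, is $O(e^{ct})$ at infinity, and $\sigma Fm_0/m=\om^n\hat\psi$ above $\Gamma$.

Write the restriction of $\psi$ to $[-T,T]$ as $\psi_++i\psi_-$, with $\psi_\pm(-t)=\overline{\psi_\pm(t)}$. If $\varphi'$ corresponds to $F'\in W_T$, then $Q(F,F')=2\pi\int\psi_+\overline{\varphi'}$. Hence $\psi_+$ is a polynomial of degree less than $n$ on $[-T,T]$. Integration by parts gives
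$$\om^n\hat\psi_+=e^{i\om T}a(\om)+e^{-i\om T}\bar a(\om),$$
where $a$ is a polynomial of degree less than $n$ and $\bar a$ has the conjugate coefficients. The function $G_1=\om^n\hat\psi_-+i(e^{i\om T}a-e^{-i\om T}\bar a)$ is real entire, and
$$\om^n\hat\psi-iG_1=2e^{i\om T}a+\om^n\int_T^\infty e^{i\om t}\psi(t)\,dt.$$
Take $G=(m/m_0)G_1$.
\end{proof}

\begin{lmm}\label{lm:indep}
Let $d=4$ and $J(T/2)\ne0$. Then the map $N\mapsto F_N$ is injective.
\end{lmm}
\begin{proof}
Suppose $F_N=0$ with $|N|=1$. Then $G_N=0$. So $N^*\Phi$ and $N^*\Phi P$ have zero scalar part, which means that $N^*\Phi$ anticommutes with $P$. By~\eqref{lax} this gives $P(0)=-NP(T)N^{-1}$. Now $t\mapsto-NP(T-t)N^{-1}$ solves~\eqref{rod} with the same initial value as $P(t)$, so the two solutions coincide. At $t=T/2$ we get $J=-J$, a contradiction.
\end{proof}

\begin{lmm}\label{lm:pairs}
Let $d=4$ and $J(T/2)\ne0$. Then every pair is $(F_N,G_N)$ for some $N\in\HH$.
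\end{lmm}
\begin{proof}
Let $(F,G)$ be a nonzero pair, and put $R=\Phi(G-FP)$. Above $\Gamma$,
$$2\sigma R=\Phi(\sigma-iP)(G-i\sigma F)+\Phi(\sigma+iP)(G+i\sigma F).$$
By Lemma~\ref{lm:decay} and~\eqref{pair}, $R$ has polynomial growth for $\IM\om\ge c+1$. The same holds in the conjugate half-plane by reality, and in the strip between them by the bounds on $F$ and $G$. So $R\in\HH[\om]$. We have
\begin{equation}\label{pell}
R^*R=G^2+\Delta F^2 .
\end{equation}
Thus $R\ne0$, and the $L^2$ conditions give $\deg R\le2$.

By~\eqref{pell}, $F$ and $G$ have finitely many common zeros. Write $(F,G)=b\,(F_\circ,G_\circ)$, where $b$ is a real polynomial and $F_\circ$, $G_\circ$ have no common zero. Then $R_\circ=R/b$ is a polynomial, of degree $\nu$ say, and $\deg b\le2-\nu$.

Let $V\subset\HH$ be the orthogonal complement of the coefficients of $R_\circ$. Then $\dim V\ge3-\nu$. For $N\in V$ we have $0=\la N,R_\circ\ra=G_\circ F_N-F_\circ G_N$. Hence $(F_N,G_N)=b_N(F_\circ,G_\circ)$ with $b_N$ real entire. By~\eqref{pell} for the pair $(F_N,G_N)$, the function $b_N^2R_\circ^*R_\circ$ is a polynomial of degree at most $4$. So $b_N$ is a polynomial of degree at most $2-\nu$.

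These polynomials form a space of dimension $3-\nu$, and $N\mapsto b_N$ is injective by Lemma~\ref{lm:indep}. Therefore $b=b_N$ for some $N\in V$.
\end{proof}

\subsection{Reflections}
Let $|N|=1$; for $r=2$ assume $N\in U$ or $N\in\spann(1,\qk)$. The control $u_N(t)=-Nu(T-t)N^{-1}$ takes values in $U$, and its final development is $\Phi_N=N\Phi^*N^{-1}$. With $g=-N^2\in K$ we get
\begin{equation}\label{refl}
\Phi_Ng=-N\Phi^*N=\Phi-2F_NN .
\end{equation}

\begin{prpstn}\label{pr:maxwell}
Let $d=4$, $T=t_Q(P)<\infty$ and $J(T/2)\ne0$. Then there is a unit quaternion $N$ with $F_N\in W_T$, orthogonal to $v$ in type II, such that $u_N\ne u$ and both controls lead to the same endpoint.
\end{prpstn}
\begin{proof}
Take $F\ne0$ in the kernel of $Q$ on $W_T$, even or odd if $r=2$. By Lemmas~\ref{lm:kernel} and~\ref{lm:pairs}, after normalization $F=F_N$ with $|N|=1$, and $G_N$ is divisible by $m/m_0$. For $r=2$, the components of $\Phi$ in $\spann(1,\qk)$ are even and those in $U$ are odd. So by injectivity $N$ lies in one of these two planes.

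In type I, \eqref{refl} gives~\eqref{same}. In type II we have $\la N,1\ra=F(0)=0$ and $\la N,P_0\ra=G_N(0)=0$. Since $J\not\equiv0$, the vector $P_0$ is a nonzero multiple of $v$. Hence either $N\in E$, or $r=2$ and $N=\pm\qk$. In the latter case $F$ is even and $m_0$ is odd, so $m$ divides $F$. In both cases~\eqref{same} holds.

If $u_N=u$, then $\Phi(g-1)=-2F_NN$. So either $F_N=0$, or all components of $\Phi$ are proportional. Both contradict Lemma~\ref{lm:indep}.
\end{proof}

\section{Cut time}
Until Subsec.~\ref{sub:five} we assume $d=4$.

\subsection{Cut time and Maxwell time}
Take the final development of the arc $[s-T/2,s+T/2]$ of a geodesic, and reduce it modulo $m_0$. In type I the remainder has four coefficients in $\HH\cong\R^4$; let $D(s,T)$ be their determinant. In type II let $D(s,T)$ be the determinant of its three coefficients and $v$.

\begin{thrm}\label{th:maxwell}
Let a geodesic with lift $P$ not be a helix, and let $J(s)\ne0$. Then
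$$\tcut=t_Q(P)=\min\{T>0\mid D(s,T)=0\},\qquad\text{where }\min\emptyset=+\infty.$$
\end{thrm}
\begin{proof}
By Th.~\ref{th:lower}, $\tcut\ge t_Q$. Suppose the geodesic is minimizing on $[0,T']$ with $T'>T=t_Q$. Since $J$ is analytic and nonzero, there is $\tau\in(0,T'-T)$ with $J(\tau+T/2)\ne0$. A shift of time preserves $\Delta$, hence $t_Q$. So Propos.~\ref{pr:maxwell} lets us change the control on $[\tau,\tau+T]$ without changing the length or the endpoint. The new control on $[0,\tau+T]$ is minimizing, hence analytic by Lemma~\ref{lm:geod}. It agrees with $u$ on $[0,\tau]$, a contradiction. Thus $\tcut=t_Q$.

If $t_Q<\infty$, then $D(s,t_Q)=0$ by Propos.~\ref{pr:maxwell}. Conversely, let $D(s,T)=0$. For the arc centered at $s$ there is $N\ne0$ such that $m_0$ divides $F_N$ and $m/m_0$ divides $G_N$. By Lemma~\ref{lm:indep}, $F_N\ne0$. Write
$$\frac{\sigma F_N^2}m=\frac{F_N(\sigma F_N-iG_N)}m+i\,\frac{F_NG_N}m .$$
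The first term is $O(|\om|^{-2})$ above $\Gamma$ by Lemma~\ref{lm:decay}. The function $F_NG_N/m$ is real entire, so its integral over $\Gamma$ is real. Hence $Q(F_N)=0$ and $T\ge t_Q$.
\end{proof}

\subsection{Straight lines}
Let $u$ be constant, so that $\Phi=e^{\om Tu}$. If $\om^2\mid m$ and $u\perp E$, then $(m/\om^2)u$ is a normal lift with $Q(F)=\int_\R F^2\om^{-2}d\om$. Thus $t_Q=\tcut=\infty$.

Now consider any problem of type I. Let $\mathcal P$ be the space of real polynomials of degree at most $2$, even if $r=2$. For each monic quadratic $p\in\mathcal P$, the polynomial $pu$ is a normal lift with $\sigma=p$. Put $t_*=\sup_pt_Q(pu)$.

\begin{prpstn}\label{pr:lines}
For a line in a problem of type I, $\tcut\le t_*$.
\end{prpstn}
\begin{proof}
Fix $T>t_*$. We show that a curve of length $T$ reaches the point of the line at time $T+\eps^2$, for every small $\eps$.

\medskip 1. Let $\mathcal C=C_c^\infty(-T,T)$, with complex values if $r=3$ and real values if $r=2$. Define a quadratic map $B\colon\mathcal C\to\mathcal P^*$ by
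$$B(h)(p)=\int_\R|\hat h|^2mp\,d\om.$$
For monic quadratic $p$, this is the sum of the values of $Q$ on $m\RE\hat h$ and $m\IM\hat h$, extended from $\R$ as entire functions. By density and Lemma~\ref{lm:tQ}, $B(\cdot)(p)\ge0$ implies $t_Q(pu)\ge T$.

The range of $B$ is a convex cone. Indeed, on the span of two functions, $B$ is a linear function of a positive semidefinite $2\times2$ matrix of rank at most one. The space of Hermitian ($r=3$) or real symmetric ($r=2$) $2\times 2$ matrices has dimension $\dim\mathcal P+1$. So any positive semidefinite matrix can be moved along the kernel of that linear function until its rank is at most one.

\medskip 2. We claim that $B$ is onto. Otherwise $B(\cdot)(p)\ge0$ for some $p\ne0$. Testing with high frequencies shows that $p$ has even degree and positive leading coefficient. Degree $2$ contradicts $T>t_*$, so we may take $p=1$.

Fix $T'\in(t_*,T)$. The minimum of $B(h)(1)/\|h\|_{L^2}^2$ on $H^2_0(-T',T')$ is attained, and it is positive. Otherwise a minimizer, extended by zero, would solve $m(i\partial)h=0$ on $(-T,T)$ and vanish near the ends. Since $m\om^2$ is bounded below on $\R$, it follows that $B(h)(\om^2+\beta)\ge0$ on $C_c^\infty(-T',T')$ for large $\beta$. This contradicts $T'>t_*$.

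Let $\ell(p)$ be the coefficient of $\om^2$ in $p$. Choose $h$ with $B(h)=-2\pi\ell$. The differential $dB_h$ is onto: if it is annihilated by $p$, then the direction $h'$ with $\hat h'=mp\hat h$ gives $p=0$.

\medskip 3. For continuous $\eta\colon[0,T]\to\mathfrak k$ solve
$$\dot\Psi=\Psi(\om u+\eta),\qquad \dot g=g\eta,\qquad \Psi(0)=g(0)=1.$$
Then $\Psi g^{-1}$ is the development of the unit control $gug^{-1}$. Let $X(\eta)\in\mathfrak g$ be the vector part of $\Phi^*\Psi(T)\bmod m$. Near the identity, an element of $\mathcal G$ is determined by its vector part. We have
$$dX_0(\eta)=\int_0^Te^{-\om(T-t)u}\,\eta(t)\,e^{\om(T-t)u}\,dt .$$
The image $\mathfrak g_1$ of $dX_0$ is spanned by $\om^j(\operatorname{ad}u)^j\mathfrak k$, $j\ge0$. It is the common kernel of the functionals $(pu,\cdot)_m$, $p\in\mathcal P$. So $\mathfrak g/\mathfrak g_1\cong\mathcal P^*$, and the class of $\om u$ is $\ell$.

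Identify the values of $h'\in\mathcal C$ with elements of $\spann(1,u)$ by $i\mapsto u$, and fix a unit vector $A\in\mathfrak k$ orthogonal to $u$. Put $\eta_{h'}(t)=2\,(m(i\partial)h')(2t-T)\,A$. The first variation of $\Psi(T)$ in this direction is $m\hat h'A$, so $dX_0(\eta_{h'})=0$. The quotient $(\Psi(T)-\Phi)/\eps$ for $\eta=\eps\eta_{h'}$ is uniformly bounded on $\Gamma$. Hence Lemma~\ref{lm:identity} gives
$$(pu,X(\eps\eta_{h'}))_m=-\eps^2B(h')(p)/2\pi+o(\eps^2)$$
for monic quadratic $p$, and by linearity for all $p\in\mathcal P$.

\medskip 4. Restrict $h'$ to a finite-dimensional space that contains $h$ and on which $dB_h$ is onto. Restrict $\eta$ to a finite-dimensional space that $dX_0$ maps onto $\mathfrak g_1$. Consider the equation
$$\eps^{-2}\big(X(\eps\eta_{h'}+\eps^2\eta)-u\sin(\eps^2\om)\big)=0\quad\text{in }\mathfrak g.$$
Its left side extends smoothly to $\eps=0$. There it is affine in $\eta$ with linear part $dX_0$, and equals $-B(h')/2\pi-\ell$ modulo $\mathfrak g_1$. So at $\eps=0$ there is a solution with $h'=h$ and surjective linearization. By the implicit function theorem there is a solution for small $\eps$. For this solution $\Psi(T)\equiv e^{\om(T+\eps^2)u}\pmod m$, as required.
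\end{proof}

\subsection{The main theorem}
\begin{thrm}\label{th:main}
Let $\deg m=4$, for either rank and either type. Then for every geodesic
$$\tcut=\sup\{t_Q(P)\mid P\text{ is a normal lift of the geodesic}\}.$$
\end{thrm}
\begin{proof}
By Theorems~\ref{th:lower} and~\ref{th:maxwell}, it remains to prove the upper bound for a helix $\gamma$. Let $\gamma$ be minimizing on $[0,T']$, and let $0<T<T'$. We show that the supremum is at least $T$.

\medskip 1. The control $u$ is the only unit minimizing control to $\gamma(T)$. Indeed, let $u_1$ be another one, with $g$ as in~\eqref{same}. Continue it by $gug^{-1}$ on $[T,T']$. The result is minimizing, hence analytic, so $u_1=gug^{-1}$. Then~\eqref{same} gives $g\Phi\equiv\Phi\pmod{m_0}$, and $g=1$.

\medskip 2. Arcs of helices from the base point depend on $3$ parameters if $r=2$, and on $6$ if $r=3$. This is less than $\dim M$. So we can choose points tending to $\gamma(T)$ that are not endpoints of helices. Take minimizers to these points, with controls $u_j$, lengths $T_j\to T$ and normal lifts $P^j$. By Th.~\ref{th:maxwell}, $T_j\le t_Q(P^j)$.

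By item~1, $u_j\to u$ weakly on $[0,T]$. So the developments converge uniformly in $t$. If $P^j(0)$ has a convergent subsequence, its limit defines a normal lift $P$ of $\gamma$ by~\eqref{lax}. Then $t_Q(P)\ge T$ by Lemma~\ref{lm:tQ}(3). Otherwise a subsequence of $P^j/|P^j(0)|$ converges uniformly to an abnormal lift $\tilde P_1\om+\tilde P_0$ of $\gamma$.

\medskip 3. Suppose $\tilde P_1\ne0$. Then $\lambda_j=|P_1^j(0)|\to\infty$, $|P_0^j|=O(\lambda_j)$, and $P_1^j(t)/\lambda_j\to\pm u(t)$ uniformly. The constants $\la u_j,P_1^j\ra/\lambda_j$ tend to $\pm1$ by weak convergence. Hence
$$\lambda_j^{-4}m(\lambda_j\om)\to\om^4,\qquad \lambda_j^{-4}\Delta_j(\lambda_j\om)\to\om^2(\om\pm1)^2.$$
The limit form is $\int_\R F^2(\om\pm1)\om^{-3}d\om$. It is negative on functions of large type concentrated near $\om=\mp1/2$, so its $t_Q$ is finite. By Lemma~\ref{lm:tQ}(3), $t_Q(P^j)=O(1/\lambda_j)$. This contradicts $T_j\to T$.

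\medskip 4. Thus $\tilde P_1=0$, and $\gamma$ is a line with $u\parallel\tilde P_0$, so $u\perp E$. In type II it has a lift with $t_Q=\infty$. In type I apply Propos.~\ref{pr:lines}.
\end{proof}

In particular, the cut time does not depend on the choice of the initial point on a geodesic.

\subsection{The Engel group and the rolling ball}
For $r=2$ write $\int_0^Tu\,dt=x\qi+y\qj$ and $z=\frac12\int(x\,dy-y\,dx)$. Then
$$\Phi=1+\om(x\qi+y\qj)+\om^2\big(2z\qk-\tfrac12(x^2+y^2)\big)+O(\om^3).$$
For the Engel group $v=\qj$, so $D=\pm2xz$. The zeros of $x$ and $z$ are computed in~\cite{AS11}. With them, Th.~\ref{th:maxwell} gives the formulas of~\cite{AS15} for inflectional and non-inflectional elasticae. For the critical elastica $\sigma=\om^2+\lambda^2$ with $\lambda>0$, so $Q>0$ for all $T$ and $\tcut=\infty$.

For the unit ball on a plane, $m=\om^2(\om^2-1/4)$. The remainder of $\Phi$ is determined by $\Phi(0)$, $\partial_\om\Phi(0)$ and $\Phi(\pm1/2)$. The angular velocity of the ball is $u$ turned by a right angle. So its orientation $q_0+q_1\qi+q_2\qj+q_3\qk$ is conjugate to $\Phi(1/2)$ by $e^{\pm\pi\qk/4}$. Up to a nonzero constant,
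$$D=q_3\,(xq_1+yq_2).$$
The two factors are the Maxwell equations of~\cite{S10}. For an elastica other than a line or a circle, $J\ne0$ away from inflection points and vertices. Thus on $\R^2\times SU(2)$ the cut time is the length of the shortest arc, centered at any one such point, for which one of these equations holds.

\subsection{Degree five}\label{sub:five}
\begin{thrm}\label{th:five}
Let $r=2$ and $m=\om^5$, so that $M$ is a Carnot group with growth vector $(2,3,5,6)$. There is a geodesic with a unique normal lift $P$ and with $\tcut>t_Q(P)$.
\end{thrm}
\begin{proof}
Fix a small $\eps>0$. Let $\tilde P$ be the solution of~\eqref{rod} with $u=\qi$, $P_0=\qj$, $P_1=\sqrt{2-4\eps^2}\,\qk$ at some instant. Then $J\not\equiv0$, the curve is not a helix, and $P=\om\tilde P$ is a normal lift for $d=5$. In an abnormal lift the coefficient of $\om^2$ lies in $\R\qk$ and commutes with $u$, so it vanishes. As in Lemma~\ref{lm:geod}, there is then no abnormal lift, and $P$ is unique. We have $\sigma=\om\tilde\sigma$ with $\tilde\sigma^2=(\om^2+1)^2-4\eps^2\om^2$.

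\medskip 1. Deform $\Gamma$ into $\R$ and the circle $|\om-i|=1/10$. On this circle $\tilde\sigma=\om^2+1-2\eps^2\om^2/(\om^2+1)+O(\eps^4)$. Hence for $F\in W_S$,
$$Q(F)=\int_\R\frac{F^2\tilde\sigma}{\om^4}\,d\om-2\pi\eps^2F(i)^2+O\big(\eps^4Se^{2.2S}\|F/\om\|_{L^2}^2\big).$$
Take $S=\frac32\log(1/\eps)$, so that $\eps^4Se^{2.2S}\to0$ as $\eps\to0$. The integral is at least $\frac12\|F/\om\|_{L^2}^2$, and $F(i)^2\le0$ for odd $F$. So $Q$ is positive on odd functions in $W_S$. On the even function $\sin^6(\om/6)\cos((S-1)\om)$ the integral stays bounded while $\eps^2F(i)^2\to\infty$. Therefore $T=t_Q(P)\le S$, and the kernel of $Q$ on $W_T$ consists of even functions. Choose the initial point of the geodesic so that $J(T/2)\ne0$.

\medskip 2. Let $F\ne0$ lie in the kernel, and take the pair $(F,G)$ of Lemma~\ref{lm:kernel}. Since $F$ is even, $\om^6\mid F$. If $G(0)=0$, then $FG/\om^7$ is real entire, and~\eqref{pair} gives
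$$Q(F/\om)=\RE\int_\Gamma\frac{\sigma F^2}{\om^7}\,d\om=\RE\Big(i\int_\R\frac{FG}{\om^7}\,d\om\Big)=0.$$
This is impossible, since $F/\om\in W_T$ is odd. Thus $G(0)\ne0$. As $G$ depends linearly on $F$, the kernel is the line $\R F$.

\medskip 3. Suppose $\tcut=T$, and take $T_j\downarrow T$. The proof of Th.~\ref{th:lower} gives $\Theta_j\ne0$ with components in $W_{T_j}$ such that
$$Q(\Theta_j)=0,\qquad 2\la\Phi(T_j),\Theta_j\ra+\la\Theta_j,\Theta_j\ra=0.$$
The numbers $c_j=\|\Theta_j/\om\|_{L^2}$ are bounded, since $|\Theta_j|\le2\min(1,T_j|\om|)$ on $\R$. Pass to a subsequence such that $c_j\to c_\infty$ and $\Theta_j/(c_j\om)\to\Theta/\om$ weakly in $L^2$, hence pointwise. The components of $\Theta$ lie in $W_T$. Compactness of the integral term in~\eqref{Qtime} gives $\Theta\ne0$ and $Q(\Theta)\le0$. So $\Theta=FN$ with $N\in\HH\setminus\{0\}$.

In the limit, $2F_N+c_\infty|N|^2F=0$. Lemma~\ref{lm:indep}, applied to $\tilde P$, shows that $c_\infty\ne0$. Hence $G$ is a multiple of $G_N=\om\la N,\Phi\tilde P\ra$. This contradicts $G(0)\ne0$.
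\end{proof}

\section{Conclusion}
The cut time has been found for every geodesic in every problem of degree four. This contains the theorems on the Engel and Cartan groups. It also covers their curved and three-dimensional analogues, including the rolling of space forms. In higher degree the quadratic form still gives a lower bound, but equality fails already in degree five.

Two questions are not settled here. We do not determine the exact cut time for $\deg m\ge5$. Also, the results on rolling concern the double cover $M$. On the configuration space itself, such as $\R^2\times SO(3)$, the distance is the smaller of the distances to the two preimages in $M$, and Th.~\ref{th:main} gives only an upper bound on the cut time.

\end{document}
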